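# VASSILIEV INVARIANTS DETERMINE THE SIGNATURE OF A KNOT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We evaluate the $\mathfrak{gl}_k$ invariant of a knot, coloured by an exterior power, near a $k$-th root of unity. As $k\to\infty$ we obtain a non-integer power of the Alexander polynomial, whose branch is given by the Tristram–Levine signature. Hence knots with the same Vassiliev invariants have the same signature function away from the roots of the Alexander polynomial. This solves a problem of X.-S. Lin.

## 1 Introduction

Dean [De] and Trapp [Tp] proved that the signature $\sigma$ is not a Vassiliev invariant. In fact no finite set of Vassiliev invariants restricts it. Call two knots $n$-similar if their Vassiliev invariants agree up to degree $n$. Ng [Ng] showed that $n$-similarity sees nothing of the concordance class except the Arf invariant. Ohyama, Taniyama and Yamada [OTY] showed that every knot is $n$-similar to one of unknotting number one. Using $n$-trivial rational tangles, Stoimenow [St] found in each $n$-similarity class knots of any even signature, and of any positive unknotting number $u$ or 4-genus $g_s$.

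These knots depend on $n$, so the results leave open what all Vassiliev invariants know together. Lin asked whether the signature is a limit of Vassiliev invariants [Oh, Problem 2.9]. We show that it is.

Let $\Delta_K$ be the symmetric Alexander polynomial with $\Delta_K(1)=1$. For a Seifert matrix $A$ and $|\omega|=1$, let $\sigma_\omega(K)$ be the signature of $(1-\omega)A+(1-\bar\omega)A^T$. Thus $\sigma=\sigma_{-1}$, and our convention gives the positive trefoil $\sigma=-2$.

**Theorem 1.1.** If $K$ and $K'$ have the same rational Vassiliev invariants of all degrees, then $\sigma_\omega(K)=\sigma_\omega(K')$ whenever $\Delta_K(\omega)\ne0$. In particular $\sigma(K)=\sigma(K')$.

**Corollary 1.1.** There are rational Vassiliev invariants $v_1,v_2,\dots$ such that $v_n(K)=\sigma(K)$ for every knot $K$ of at most $n$ crossings.

So the independence results quoted above all fail in the limit.

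**Corollary 1.2.** For $K,K'$ as in theorem 1.1, the algebraic concordance classes of $K$ and $K'$ differ by an element of finite order. Moreover $u(K')\ge g_s(K')\ge|\sigma_\omega(K)|/2$ for every $\omega$ of prime power order.

Theorem 1.1 comes from an explicit formula. Let $P_{k,r}(K;v)$ be the $U_v(\mathfrak{gl}_k)$ invariant of the 0-framed knot $K$, coloured by the $r$-th exterior power of the vector representation and normalized to be 1 on the unknot. For $r=1$, a positive crossing has eigenvalues $v$ and $-v^{-1}$ before the framing correction.

**Theorem 1.2.** Let the knot $K$ be the closure of a braid with $m\ge2$ strands and $c$ crossings. Let $\theta\in(0,\frac12)$ and $x>(m+1)(m+2)+c$ be irrational, and put $\omega=e^{2\pi\mathrm i\theta}$. Then
$$\lim_{k\to\infty}P_{k,\lfloor\theta k\rfloor}\bigl(K;\,e^{\pi\mathrm i/(k+1-x)}\bigr)=|\Delta_K(\omega)|^x\,e^{\pi\mathrm ix\,\sigma_\omega(K)/2}.$$

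The closest earlier work known to us is that of Garoufalidis [Ga]. He conjectured a formula, in terms of the coloured Jones function, for the jumps of $\sigma_\omega$ at simple roots of $\Delta_K$. Integer powers of $\Delta_K$ are well-known limits of quantum invariants. The power $-1$ appears in the Melvin–Morton–Rozansky theorem [BG, Ro], which holds analytically near $\omega=1$ [GL]. Positive powers come from the Links–Gould invariants [KP]. But an integer power shows $\sigma_\omega$ only modulo 4.

As in [Ro, KP], our limit is governed by the Burau representation. Its Hermitian form was found by Squier [Sq] and related to signatures by Gambaudo and Ghys [GG].

The main step is the estimate in section 3. It combines unitarity in the manner of Wenzl [We] with a splitting $k=k'+n$ as in Jaeger's composition product [Jae]. It shows that for large $x$ a state sum for $P_{k,r}$ converges absolutely, uniformly in $k$. We identify the limit in section 4, prove the above results in section 5, and list some questions in section 6.

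## 2 Exterior powers

Fix $m\ge2$ and irrational numbers $\theta\in(0,\frac12)$ and $x>0$. For large $k$ put
$$\ell=k+1-x,\quad v=e^{\pi\mathrm i/\ell},\quad h=v-v^{-1},\quad r=\lfloor\theta k\rfloor,\quad z=v^r,\quad [a]=\frac{\sin(\pi a/\ell)}{\sin(\pi/\ell)}.$$
Then $v$ is not a root of unity, $[\ell-a]=[a]$, $h\to0$ and $z^2\to\omega$. All limits are for $k\to\infty$. Constants $C$ are independent of $k$ and of the indices called $y$.

Let $V_a$ be the $a$-th exterior power for $U_v(\mathfrak{gl}_k)$. Put $V=V_r$, and let $d$ be its quantum dimension. For $a+b\le k$, the module $V_a\otimes V_b$ is the sum of distinct irreducibles indexed by $0\le y\le\min(a,b)$. Their Young diagrams have columns of lengths $a+b-y$ and $y$, and their quantum dimensions are
$$\frac{[a+b-2y+1]}{[a+b-y+1]}\begin{bmatrix}k\\a+b-y\end{bmatrix}\begin{bmatrix}k+1\\y\end{bmatrix}.\tag1$$
In a product of $m$ exterior powers we call the factors *strands*. Let $\Pi^i_y$ be the projector to the summand $y$ on strands $i,i+1$, and put $Y_i=\sum_y y\,\Pi^i_y$.

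Write $\operatorname{Tr}Z=\operatorname{tr}(\kappa Z)$ for the quantum trace, where $\kappa$ is the pivotal element, and put $\tau=\operatorname{Tr}/d$. Closing the last strand, that is, taking the partial quantum trace, sends intertwiners to intertwiners. By (1), it sends $\Pi_y$ on $V\otimes V$ to the scalar
$$w_y=\frac{[2r-2y+1]}{[2r-y+1]}\ \prod_{j=r+1}^{2r-y}\frac{[j-x]}{[j]}\ \prod_{j=1}^{y}\frac{[j-1-x]}{[j]}.\tag2$$
After division by the framing factor $v^{r(k-r+1)}$, the $i$-th braid generator acts on $V^{\otimes m}$ by $\rho(Y_i)$, where
$$\rho(y)=(-1)^{r-y}v^{-r(k+1)+y(2r+1-y)}\longrightarrow e^{-\pi\mathrm i\theta x}(-\omega)^y.\tag3$$
If $K$ is the closure of $\beta$, then $P_{k,r}(K;v)=\tau(\beta)$.

**Lemma 2.1.** For fixed $y$ we have $w_y\to(2\cos\pi\theta)^{-x}(-1)^y\binom xy$. For all $0\le y\le r$, the absolute values of the two products in (2) are within constant factors of $1$ and of $(1+y)^{-1-x}$ respectively. The same holds for negative irrational $x$.

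**Proof.** For large $j\le2r+O(1)$,
$$\log\frac{[j-x]}{[j]}=-\frac{\pi x}{\ell}\cot\frac{\pi j}\ell+O(j^{-2}),\qquad\frac\pi\ell\cot\frac{\pi j}\ell=\frac1j+O(\ell^{-1}),$$
and likewise with $x+1$ for $x$. Sum over $j$, and use $\int_\theta^{2\theta}\pi\cot\pi t\,dt=\log(2\cos\pi\theta)$. The finitely many remaining factors have non-zero limits. $\square$

**Example 2.1.** For the positive trefoil, dominated convergence gives
$$P_{k,r}=\sum_y\rho(y)^3w_y\longrightarrow e^{-3\pi\mathrm i\theta x}\Bigl(\frac{1+\omega^3}{2\cos\pi\theta}\Bigr)^x,$$
with the principal branch. This is $|\Delta(\omega)|^x$ for $\theta<\frac16$ and $|\Delta(\omega)|^xe^{-\pi\mathrm ix}$ for $\theta>\frac16$.

For more strands we need $U=U_v(\mathfrak{gl}_m)$. It has generators $E_i,F_i,L_a^{\pm1}$. With $K_i=L_iL_{i+1}^{-1}$, the coproduct is
$$E_i\mapsto E_i\otimes K_i+1\otimes E_i,\qquad F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i.$$
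Let $U_i\cong U_v(\mathfrak{gl}_2)$ be the $i$-th simple root subalgebra, and $S$ the quantum exterior algebra of $\mathbf C^m$. We write $T_i$ both for Lusztig's automorphisms and for the operators implementing them on modules [Jan, ch. 8].

We use quantum skew Howe duality [CKM, §4] in the following form.

* The algebra $U$ acts on $\mathbf V_k=\bigoplus V_{a_1}\otimes\dots\otimes V_{a_m}$ and generates all intertwiners. The summands are its weight spaces, and $U_i$ acts on strands $i,i+1$ only.
* The irreducible $U$-modules which occur are the $M_\lambda$ with $k\ge\lambda_1\ge\dots\ge\lambda_m\ge0$. The multiplicity space of $M_\lambda$ is the irreducible $U_v(\mathfrak{gl}_k)$-module with column lengths $\lambda_a$. So $\Pi^i_y$ projects to the $U_i$-isotypic part of highest weight $(a_i+a_{i+1}-y,\,y)$.
* The monomial basis of $\mathbf V_k$ is indexed by $m\times k$ matrices with entries 0 and 1, whose rows are the strands. Up to rescaling basis vectors, reading these matrices by columns identifies $\mathbf V_k$ with the $U$-module $S^{\otimes k}$.

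## 3 Estimating traces

Our representation of the braid group is not unitary, so we compare it with one that is. Put
$$n=\lceil x\rceil+m,\qquad k'=k-n.$$
A prime marks objects defined with $k'$ instead of $k$, but with the same $v$ and $r$. In (2) this replaces $x$ by $x-n\in(-m-1,-m)$. Lemma 2.1 gives
$$0<w'_y\le C(1+y)^m,\qquad|w_y|\le C(1+y)^{-n}w'_y.\tag4$$
Call a weight *near* if all its coordinates are $r+O(1)$. By (1), the first bound in (4) also holds for strands of near weight, and such a strand has quantum dimension at most $Cd'$.

We have $k'+m<\ell$, and $[j]$ has the sign of $j$ for $|j|<\ell$. So the Gelfand–Tsetlin formulas [KS, §7.3] give each $M_\lambda$ in $\mathbf V_{k'}$ a positive definite inner product, with orthogonal weight spaces and $E_i^*=F_i$. We call such modules *unitary*. The intertwiners of $\mathbf V_{k'}$ now form a $C^*$-algebra $\mathcal C=\bigoplus\operatorname{End}M_\lambda$. By the hook-content formula, $\operatorname{Tr}'$ is a positive trace on it.

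Make the monomial basis of $S^{\otimes n}$ orthonormal, and put
$$\mathcal M=\mathcal C\otimes\operatorname{End}(S^{\otimes n}).$$
Since $\mathbf V_k=\mathbf V_{k'}\otimes S^{\otimes n}$, this algebra contains the image of $U$, and hence all intertwiners of $\mathbf V_k$. Let $\|\cdot\|$ be its $C^*$-norm. Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be the trace and Hilbert–Schmidt norms for $\operatorname{Tr}'\otimes\operatorname{tr}$. The operator $\kappa$ differs from $\kappa'\otimes1$ by a unitary element of $\mathcal M$, so
$$|\operatorname{Tr}Z|\le\|Z\|_1\qquad(Z\in\mathcal M).\tag5$$

**Lemma 3.1.** On near weight spaces of $\mathbf V_k$ or $\mathbf V_{k'}$, the operators $hE_i$, $hF_i$ and $T_i^{\pm1}$ have norm at most $C$, and $\|f(Y_i)\|\le C\max|f|$ for every function $f$.

**Proof.** On a unitary irreducible $U_i$-module, $hE_i$ and $hF_i$ have norm at most 2, $T_i$ is unitary, and $Y_i$ is a scalar. This settles the case of $\mathbf V_{k'}$.

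The algebra $\mathcal M$ acts faithfully on the Hilbert space $\bigoplus M_\lambda\otimes S^{\otimes n}$. Over $U_i$, both $M_\lambda$ and $S$ are orthogonal sums of unitary irreducibles. Those in $S$ have dimension 1 or 2. Those in $M_\lambda$ which contribute to near weights have dimension at most $2r+O(1)$.

Tensor a unitary irreducible of dimension $j\le2r+O(1)$ with the two-dimensional one. The Clebsch–Gordan formulas [KS, §3.4] identify the product with an orthogonal sum of unitary irreducibles, by a matrix of size at most 2 on each weight space. The entries of these matrices and of their inverses have absolute values $\sqrt{[a]/[j]}$ with $0\le a\le j$. They are bounded, because $j/\ell\le2\theta+o(1)$ stays away from 1.

After $n$ such steps we have an isomorphism to a unitary $U_i$-module which is bounded together with its inverse. $\square$

A product $\Pi^1_{y_1}\Pi^2_{y_2}\cdots\Pi^{m-1}_{y_{m-1}}$ on $V^{\otimes m}$ will be called a *run*. For a tuple $y$ put $|y|=\max y_j$.

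**Lemma 3.2.** A run $G$ satisfies $\|G\|_2^2\le Cd'(1+|y|)^{m^2}$.

**Proof.** Expand each $\Pi^i_{y_i}$ in the matrix units of $S^{\otimes n}$. A coefficient $A_i$ is an element of $U_i$ acting between near weight spaces of $\mathbf V_{k'}$, and $\|A_i\|\le C$ by lemma 3.1.

Tensoring with a polynomial representation cannot decrease the second coordinate of a highest weight. So $A_i$ is supported where $Y_i'\le y_i$. Thus $A_iA_i^*$ is a function of $Y'_i$ with values in $[0,C]$, vanishing beyond $y_i$.

It suffices to bound $\operatorname{Tr}'(A_1\cdots A_{m-1}A_{m-1}^*\cdots A_1^*)$. Only the two middle factors involve the last strand. By (4), closing it replaces them by a scalar of size at most $C(1+y_{m-1})^{m+1}$. Repeat this until one strand is left, which contributes at most $Cd'$. $\square$

Let $\mathcal B$ be the algebra of sequences, indexed by large $k$, of intertwiners of $V^{\otimes m}$ with bounded norm. By lemma 3.1 it contains every fixed braid and the $T_i^{\pm1}$.

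**Proposition 3.1.** Let $B_0,\dots,B_p\in\mathcal B$, and suppose that
$$W=B_0\Pi^{i_1}_{y_1}B_1\cdots\Pi^{i_p}_{y_p}B_p$$
contains three disjoint runs, with $B_j=1$ inside them. Then $|\tau(W)|\le C(1+|y|)^{m^2-n}$.

**Proof.** Let $b=y_j=|y|$. Rotate $W$ cyclically so that it starts with $\Pi^{i_j}_b$, and conjugate by a fixed braid which carries this projector to $\Pi^1_b$. The result $Z$ satisfies $\operatorname{Tr}W=\operatorname{Tr}(\Pi_b^1Z)$. At least two runs survive the rotation, so lemmas 3.1 and 3.2 give
$$\|Z\|_1\le Cd'(1+b)^{m^2}.$$
Closing strands $m,\dots,3$ of $Z$ gives an intertwiner $\sum_a\mu_a\Pi_a$ of $V\otimes V$, and $\tau(W)=\mu_bw_b$.

We read off $\mu_b$ on a unitary subspace. Let $J\in\mathcal M$ project to the basis matrices whose first two rows vanish in the last $n$ columns. It acts on the first two strands only and commutes with $U_1$. Its image in $V\otimes V$ is $V'\otimes V'$. There $\Pi_b$ acts as $\Pi'_b$, and $\kappa$ acts as $\kappa'$ times a scalar of modulus one. Hence by (5),
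$$|\mu_b|\,d'w_b'=|\operatorname{Tr}(J\Pi^1_bZ)|\le C\|Z\|_1.$$
So $|\tau(W)|\le C(1+b)^{m^2}|w_b|/w'_b$, and (4) finishes the proof. $\square$

**Remark 3.1.** Replace the projectors in $W$ by functions $f_j(Y_{i_j})$ with $\prod|f_j(y_j)|\le C(1+|y|)^a$. If $n>m^2+p+a$, the expansion of the trace in projectors is dominated by a convergent series independent of $k$.

## 4 Passing to the limit

Let $H$ have basis $u_1,\dots,u_{m-1}$. Give it the Hermitian form $Q$ with $Q_{ii}=1$, $Q_{i,i\pm1}=-1/(2\cos\pi\theta)$ and all other entries zero. The leading principal minor of size $a$ is
$$\frac{\sin((a+1)\pi\theta)}{(2\cos\pi\theta)^a\sin\pi\theta}\ne0.$$
Let $p_i$ be the orthogonal projection to $u_i$, so that $p_iu_j=Q_{ij}u_i$.

Fix a word $i_1,\dots,i_N$ which ends in four copies of $1,2,\dots,m-1$. For $s\in\mathbf C^N$ put
$$g_j=1+(s_j-1)p_{i_j},\qquad g=g_1\cdots g_N,\qquad D(s)=\frac{\sin\pi\theta}{\sin m\pi\theta}\det(1-g).$$
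As the $p_i$ have rank one, $D$ is affine in each $s_j$. The *slice* is the set where $s_j=1$ for all but the last $m-1$ indices.

**Lemma 4.1.**

(i) On the slice, the coefficients of the characteristic polynomial of $g$ are algebraically independent, and $D=\prod(1-s_j)/(2\cos\pi\theta)$, the product being over the last $m-1$ indices.

(ii) $D$ has no zero in the open unit polydisc, and is positive at its real points.

**Proof.** (i) Call the free variables $1-\eta_1,\dots,1-\eta_{m-1}$, so that $1-g=\sum\eta_ip_i+O(\eta^2)$. Consider the $a$-th elementary symmetric function of the eigenvalues of $1-g$. Its lowest part is the sum of the principal $a\times a$ minors of $\operatorname{diag}(\eta)Q$, whose lexicographically leading monomial is $\eta_1\cdots\eta_a$. This proves independence. For $a=m-1$ there are no higher terms, because the determinant is affine in each variable.

(ii) We have $Q(g_jw,g_jw)=Q(w,w)-(1-|s_j|^2)|Q(w,u_{i_j})|^2$. If $gw=w$, all these successive losses vanish. Then $w$ is orthogonal to every $u_i$, so $w=0$. At real points $D$ is real, and (i) gives its sign. $\square$

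Choose the branch of $\log D$ which is real at real points. It extends continuously to the points of the closed polydisc where $D\ne0$, and $D^x$ extends continuously to the whole closed polydisc.

**Proposition 4.1.** If $n>m^2+N+6$, then $\tau(\Pi^{i_1}_{y_1}\cdots\Pi^{i_N}_{y_N})$ tends to the coefficient of $s_1^{y_1}\cdots s_N^{y_N}$ in $D^x$.

The proof needs two lemmas, which say that inside traces the $Y_i$ asymptotically satisfy the Lie relations of the $p_i$.

For the moment let $v$ and $z$ be variables. For $a<b$ put
$$e_{ab}=T_a\cdots T_{b-2}(hE_{b-1}),\qquad e_{ba}=T_a\cdots T_{b-2}(hF_{b-1}).$$
Let $\mathcal U$ be the $\mathbf C[v^{\pm1}]$-algebra generated by these elements and the $L_a^{\pm1}$. By De Concini and Procesi [DP, §12], $\mathcal U$ is a Hopf subalgebra stable under the $T_i^{\pm1}$, it has a basis of ordered monomials, and it is commutative modulo $v-1$.

Let $R$ be the local ring of rational functions in $(v,z)$ regular at $(1,e^{\pi\mathrm i\theta})$, with maximal ideal $\mathfrak p$. Take the weight zero part of $\mathcal U$, extend scalars to $R$, and set all $L_a=z$. Call the result $\mathcal A$. It is free over $R$ on the ordered monomials of weight zero in the $e_{ab}$. By lemma 3.1, its action on $V^{\otimes m}$ gives a homomorphism $\mathcal A\to\mathcal B$.

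A symmetric power of $\mathbf C^m$ has a basis $|\mathbf a\rangle$ indexed by its weights. In this basis $E_i$ and $F_i$ shift $\mathbf a$ with coefficients $[a_{i+1}]$ and $[a_i]$. By induction, for $i<j$ the coefficients of $e_{ij}$ and $e_{ji}$ are
$$h[a_j]\,v^{a_{i+1}+\dots+a_{j-1}}\quad\text{and}\quad h[a_i]\,v^{-a_{i+1}-\dots-a_{j-1}}.\tag6$$
On near weights these are Laurent polynomials in $v$ and $z=v^r$. So the action on $|r,\dots,r\rangle$, for all large $r$, defines a character $\chi:\mathcal A\to R$. Let $\mathfrak m$ be its kernel. It contains
$$\gamma_i=\frac{\chi(e_{i,i+1}e_{i+1,i})-e_{i,i+1}e_{i+1,i}}{z^2-z^{-2}}.$$
On $V^{\otimes m}$ we have $E_iF_i=[r-Y_i][r+1-Y_i]$, and therefore
$$\gamma_i/h=\frac{[Y_i][2r+1-Y_i]}{[2r]}=Y_i+hB(1+Y_i)^2\quad\text{with }B\in\mathcal B.\tag7$$

**Lemma 4.2.** There is a surjective linear map $\psi:\mathfrak m\to\mathfrak{gl}(H)$ with kernel $\mathfrak m^2+\mathfrak{pm}$, such that $\psi(\gamma_i)=p_i$ and $\psi([a,b]/h)=[\psi a,\psi b]$.

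**Proof.** Tensor the $(mr-1)$-st symmetric power with $\mathbf C^m$. The space of weight $\mathbf r=(r,\dots,r)$ has the basis $|\mathbf r-\epsilon_a\rangle\otimes\epsilon_a$, and gives a representation $\chi_1:\mathcal A\to\operatorname{Mat}_m(R)$. Modulo $h$, the Hopf algebra $\mathcal U$ acts on $\mathbf C^m$ by its counit, so $\chi_1\equiv\chi\cdot1$.

For $a\in\mathfrak m$, let $\psi(a)$ be the value of $\chi_1(a)/h$ at $\mathfrak p$. This map kills $\mathfrak m^2+\mathfrak{pm}$. The element $[a,b]/h$ lies in $\mathfrak m$, and the bracket formula is clear.

The coproduct shows that $\chi_1(\gamma_i)/h$ is zero except for the block
$$\frac1{z+z^{-1}}\begin{pmatrix}z^{-1}&-1\\-1&z\end{pmatrix}$$
in positions $i,i+1$. So $\psi(\gamma_i)=u_iu_i^T$ for vectors $u_i$ with $u_i^Tu_j=Q_{ij}$. As $Q$ is invertible, the matrices $p_{ij}=u_iu_j^T$ span a copy of $\mathfrak{gl}(H)$, with $p_{ii}=p_i$.

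A Lie algebra containing $p_i$ and $\xi$ contains $p_i\xi(1-p_i)$, an eigencomponent of $\xi$ for $\operatorname{ad}p_i$. Now $p_ip_{jl}(1-p_i)=Q_{ij}(p_{il}-Q_{li}p_i)$. By induction on $|i-l|$, the image of $\psi$ contains all $p_{il}$.

It remains to show that $\mathfrak m/(\mathfrak m^2+\mathfrak{pm})$ has dimension at most $(m-1)^2$. This is the cotangent space at $\chi$ of the ring of weight zero polynomials in commuting variables $e_{ab}$. Invert the $m-1$ products $e_{i,i+1}e_{i+1,i}$, which do not vanish at $\chi$. The resulting ring is generated by these products, their inverses, and one monomial for each of the other $(m-1)(m-2)$ variables. $\square$

**Lemma 4.3.** For $a\in\mathfrak m$, the operator $a/h$ on $V^{\otimes m}$ is a finite sum of terms $B(1+Y_i)B'$ with $B,B'\in\mathcal B$.

**Proof.** Write $\equiv$ for congruence modulo the ideal of $\mathcal B$ generated by the $h(1+Y_i)$. We must show that $a\equiv\chi(a)$ for all $a\in\mathcal A$.

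The ideal contains $h$, so the image of $\mathcal A$ in the quotient is commutative. By (7) it contains the $\gamma_i$. Put $\delta=z-z^{-1}$. Conjugating by the $T_i$ gives $e_{ab}e_{ba}\equiv\delta^2$.

If $m\ge3$, consider $X=e_{13}e_{21}e_{32}$ and $X'=e_{31}e_{12}e_{23}$. Here $e_{13}=h(E_1E_2-v^{-1}E_2E_1)$ and $e_{31}=h(F_2F_1-vF_1F_2)$. Also
$$T_1^{-1}e_{23}=v^{-1}(e_{23}e_{12}-e_{13}),\qquad T_1^{-1}e_{32}=-v(e_{21}e_{32}+e_{31}).$$
The product of these two elements is $\equiv\delta^2$, which gives $X-X'\equiv\delta^4$. Together with $XX'\equiv\delta^6$, this yields
$$(X-z\delta^3)(X+z^{-1}\delta^3)\equiv0.\tag8$$

We show that the second factor is invertible. The quantum trace construction of [FRT] gives a central element $\Omega\in\mathcal U$ of $U_v(\mathfrak{gl}_3)$, acting at highest weight $\lambda$ by $\sum_{a=1}^3v^{2(\lambda_a+2-a)}$. In $\mathcal A/h\mathcal A$ it equals
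$$z^2\bigl(3+e_{12}e_{21}+e_{23}e_{32}+e_{13}(e_{31}+e_{21}e_{32})\bigr).$$
Hence $\Omega-2z^4-z^{-2}\equiv z^2(X+z^{-1}\delta^3)$.

By lemma 3.1 and the counit argument of lemma 4.2, $\Omega$ differs by $O(h)$ in norm from the normal operator $\Omega\otimes1\in\mathcal M$. The eigenvalues of the latter on $V^{\otimes m}$ are $\sum_a e^{2\pi\mathrm i\lambda_a/\ell}+O(h)$, with $0\le\lambda_a<\ell$ and $\sum\lambda_a=3r+O(1)$.

Suppose that such eigenvalues tend to $2\omega^2+\omega^{-1}$ along a subsequence. Three unit complex numbers are determined by their sum and product. So the $\lambda_a/\ell$ would accumulate at $2\theta,2\theta,1-\theta$, whose sum is not $3\theta$. This contradiction shows that $\Omega-2z^4-z^{-2}$ is invertible in $\mathcal B$. Then (8) gives $X\equiv z\delta^3$.

The same holds on any three consecutive strands. Conjugating, we get $e_{a,b+1}e_{ba}e_{b+1,b}\equiv z\delta^3$ for $a<b<m$. These monomials and the $e_{ab}e_{ba}$ generate the group of Laurent monomials of weight zero. By (6), they are congruent to their values under $\chi$, which are units. So every monomial of weight zero is congruent to its value under $\chi$. $\square$

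**Proof of proposition 4.1.** By proposition 3.1, it suffices to consider a subsequence along which all the traces in question converge. Let $\Phi(s)$ be the power series of their limits. It is holomorphic in the open polydisc and continuous on the closed one.

For $s_j=e^{\mathrm i\varphi_j}$ put $G_j=e^{\mathrm i\varphi_jY_{i_j}}$. By remark 3.1, $\tau(G_1\cdots G_N)\to\Phi$ on the torus, together with first derivatives. On the slice we can close the strands one by one. Lemmas 2.1 and 4.1 then give $\Phi=D^x$ there.

Call an operator *negligible* if it is a finite sum of terms
$$o(1)\,B(1+Y_i)^aB'(1+Y_l)^bB'',\qquad a+b\le3,\quad B,B',B''\in\mathcal B.$$
Insert such an operator into $G_1\cdots G_N$, possibly splitting one factor in two. The expansion has at most $N+3$ projectors, and three of the four runs remain. So the trace tends to zero by remark 3.1, uniformly in the angles.

Choose a linear section of $\psi$. For $\xi\in\mathfrak{gl}(H)$, let $\xi^\sharp$ be its lift divided by $h$. By lemma 4.3, $a/h$ is negligible for $a\in\mathfrak m^2+\mathfrak{pm}$. Lemmas 4.2, 4.3 and (7) therefore show that
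$$Y_i-p_i^\sharp\quad\text{and}\quad[Y_i,\xi^\sharp]-[p_i,\xi]^\sharp\quad\text{are negligible}.\tag9$$

Fix $\varphi$, and put $f_j(\xi)=\tau(G_1\cdots G_j\,\xi^\sharp\,G_{j+1}\cdots G_N)$. These functionals are bounded in $k$, so along a further subsequence $f_0$ tends to some $f$.

With $Y=Y_{i_j}$ and $p=p_{i_j}$, replace $G_j$ in $\tau(G_1\cdots G_N)$ by
$$e^{\mathrm itY}\bigl(e^{-\mathrm itp}\xi e^{\mathrm itp}\bigr)^\sharp e^{\mathrm i(\varphi_j-t)Y}.$$
By (9), the derivative in $t$ tends to zero uniformly. Hence $f_{j-1}(\xi)-f_j(g_j^{-1}\xi g_j)\to0$. Also $f_0=f_N$, and $\partial_j\Phi=\mathrm i\lim f_j(p_{i_j})$ by (9), where $\partial_j=\partial/\partial\varphi_j$. We conclude that
$$f(g^{-1}\xi g)=f(\xi),\qquad\partial_j\Phi=f(\partial_jg\cdot g^{-1}).$$

If $g$ has distinct eigenvalues, the first equation gives $f(\xi)=\operatorname{tr}(Z\xi)$ with $Z$ a linear combination of $g,\dots,g^{m-1}$. The second then says that $d\Phi$ is a linear combination of the $d\operatorname{tr}g^a$. So near such a point of the torus, $\Phi$ is constant along curves on which the characteristic polynomial of $g$ is constant. The same is true of $D^x$ where $D\ne0$.

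On the torus $g$ preserves $Q$. Its characteristic polynomial therefore lies in the manifold of monic self-inversive polynomials of degree $m-1$, which has real dimension $m-1$. By lemma 4.1, at a generic point of the slice in the torus, $g$ has distinct eigenvalues, $D\ne0$, and the slice maps to this manifold by a local diffeomorphism.

Near that point the characteristic polynomial is a submersion whose local fibres are connected and meet the slice. So $\Phi=D^x$ on an open subset of the torus. Boundary uniqueness for holomorphic functions, applied one variable at a time, gives $\Phi=D^x$ everywhere. $\square$

## 5 Signatures

**Proof of theorem 1.2.** Let the braid have letters $i_1,\dots,i_c$ with exponents $\varepsilon_j=\pm1$, and put $\varepsilon=\sum\varepsilon_j$. Append four copies of $1,\dots,m-1$ with exponents $\varepsilon_j=0$. Then $N=c+4(m-1)$, and the hypothesis on $x$ gives $n>m^2+N+6$. We have
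$$P_{k,r}(K;v)=\sum_y\tau(\Pi^{i_1}_{y_1}\cdots\Pi^{i_N}_{y_N})\prod_j\rho(y_j)^{\varepsilon_j},$$
with $|\rho|=1$. By (3) and propositions 3.1 and 4.1, this tends to $e^{-\pi\mathrm i\theta x\varepsilon}D(s)^x$, where $s_j=(-\omega)^{\varepsilon_j}$.

The matrices $1-(1+\omega)p_i$ form the reduced Burau representation at $\omega$. Burau's formula [Jo, §7] thus reads $e^{-\pi\mathrm i\theta\varepsilon}D(s)=\Delta_K(\omega)$. If this number is zero, we are done. Otherwise define $\varsigma$ by
$$\log D(s)-\pi\mathrm i\theta\varepsilon=\log|\Delta_K(\omega)|+\pi\mathrm i\varsigma/2.$$
Then $\varsigma$ is an even integer independent of $x$, the sign of $\Delta_K(\omega)$ is $(-1)^{\varsigma/2}$, and our limit is $|\Delta_K(\omega)|^xe^{\pi\mathrm ix\varsigma/2}$.

It remains to prove that $\varsigma=\sigma_\omega(K)$. Both sides are constant near the given $\theta$, so we may assume that $\omega$ is transcendental. Then no Alexander polynomial of a knot vanishes at $\omega$. If the closure is the unknot, the limit is 1 for all large irrational $x$, and so $\varsigma=0$.

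Now change the $j$-th crossing, and let $\varsigma_\pm$ belong to $\varepsilon_j=\pm1$. As a function of $s_j$ alone, $D$ is affine and not identically zero. By lemma 4.1 and Hurwitz's theorem, it has no zero with $|s_j|<1$. So it is a constant multiple of $1-bs_j$ with $|b|\le1$, and
$$\tfrac\pi2(\varsigma_+-\varsigma_-)=\arg(1+b\omega)-\arg(1+b\omega^{-1})-2\pi\theta,$$
with both arguments in $(-\frac\pi2,\frac\pi2)$. The right side lies in $(-2\pi,\pi)$. Hence $\varsigma_+-\varsigma_-\in\{0,-2\}$.

The signature has the same properties, which underlie Conway's way of computing it (see [Gi]). Indeed, the determinant of the defining Hermitian form shows that $\Delta_K(\omega)$ has sign $(-1)^{\sigma_\omega/2}$. And $\sigma_\omega(K_+)-\sigma_\omega(K_-)\in\{0,-2\}$, because suitable Seifert matrices differ in one diagonal entry.

So $\varsigma$ and $\sigma_\omega$ change in the same way under each crossing change. The closed braid can be unknotted by crossing changes, which completes the proof. $\square$

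**Proof of theorem 1.1.** The Taylor coefficients of $P_{k,r}(K;e^t)$ are rational Vassiliev invariants [BL]. So $K$ and $K'$ have the same Laurent polynomials $P_{k,r}$, and likewise the same Alexander polynomial.

Let $\omega$ be transcendental on the upper half of the unit circle. Theorem 1.2 gives
$$e^{\pi\mathrm ix(\sigma_\omega(K)-\sigma_\omega(K'))/2}=1$$
for all large irrational $x$. Hence $\sigma_\omega(K)=\sigma_\omega(K')$. The general case follows, since $\sigma_\omega=\sigma_{\bar\omega}$ is locally constant away from the roots of $\Delta_K$. Finally, $\Delta_K(-1)$ is odd. $\square$

**Proof of corollaries 1.1 and 1.2.** Rational Vassiliev invariants form an algebra containing the constants. On a finite set of knots, they therefore realize every rational-valued function which agrees on knots they cannot separate. By theorem 1.1, $\sigma$ is such a function. This gives corollary 1.1.

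An algebraic concordance class whose signature function vanishes almost everywhere has finite order [Le]. Roots of unity of prime power order are not roots of $\Delta_K$, and for them $|\sigma_\omega|\le2g_s\le2u$ [Mu, Tr]. This gives corollary 1.2. $\square$

**Remark 5.1.** Mullins [Mul] expressed the Casson–Walker invariant of the double branched cover by the Jones polynomial and the signature. So this invariant too is determined by the Vassiliev invariants of the knot.

## 6 Odds & Ends

Our formula uses $\mathfrak{gl}_k$ for infinitely many $k$, and it does not settle the question raised in [Ga].

**Question 6.1.** Does the coloured Jones function alone determine the signature?

Corollary 1.2 leaves out the torsion of the algebraic concordance group, which is detected at finite primes.

**Question 6.2.** Is there a $p$-adic analogue of theorem 1.2? Do Vassiliev invariants determine the whole algebraic concordance class?

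At a root of $\Delta_K$, the right side of theorem 1.2 vanishes and has no argument.

**Question 6.3.** Do Vassiliev invariants determine the signature and the nullity at such a root?

By [St], the degrees of the invariants $v_n$ in corollary 1.1 must tend to infinity. Our compactness argument gives no upper bound for them.

**Question 6.4.** Can their degree be bounded by a polynomial in $n$?

## References

[BG] D. Bar-Natan and S. Garoufalidis, *On the Melvin–Morton–Rozansky conjecture*, Invent. Math. 125 (1996).

[BL] J. Birman and X.-S. Lin, *Knot polynomials and Vassiliev's invariants*, Invent. Math. 111 (1993).

[CKM] S. Cautis, J. Kamnitzer and S. Morrison, *Webs and quantum skew Howe duality*, Math. Ann. 360 (2014).

[De] J. Dean, *Many classical knot invariants are not Vassiliev invariants*, J. Knot Theory Ramifications 3 (1994).

[DP] C. De Concini and C. Procesi, *Quantum groups*, in Lecture Notes in Math. 1565, Springer, 1993.

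[FRT] L. Faddeev, N. Reshetikhin and L. Takhtajan, *Quantization of Lie groups and Lie algebras*, Leningrad Math. J. 1 (1990).

[Ga] S. Garoufalidis, *Does the Jones polynomial determine the signature of a knot?*, arXiv:math/0310203.

[GG] J.-M. Gambaudo and É. Ghys, *Braids and signatures*, Bull. Soc. Math. France 133 (2005).

[Gi] C. Giller, *A family of links and the Conway calculus*, Trans. Amer. Math. Soc. 270 (1982).

[GL] S. Garoufalidis and T. Lê, *Asymptotics of the colored Jones function of a knot*, Geom. Topol. 15 (2011).

[Jae] F. Jaeger, *Composition products and models for the homfly polynomial*, Enseign. Math. 35 (1989).

[Jan] J. C. Jantzen, *Lectures on quantum groups*, Amer. Math. Soc., 1996.

[Jo] V. Jones, *Hecke algebra representations of braid groups and link polynomials*, Ann. of Math. 126 (1987).

[KP] B.-M. Kohli and B. Patureau-Mirand, *Other quantum relatives of the Alexander polynomial through the Links–Gould invariants*, Proc. Amer. Math. Soc. 145 (2017).

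[KS] A. Klimyk and K. Schmüdgen, *Quantum groups and their representations*, Springer, 1997.

[Le] J. Levine, *Invariants of knot cobordism*, Invent. Math. 8 (1969).

[Mu] K. Murasugi, *On a certain numerical invariant of link types*, Trans. Amer. Math. Soc. 117 (1965).

[Mul] D. Mullins, *The generalized Casson invariant for 2-fold branched covers of $S^3$ and the Jones polynomial*, Topology 32 (1993).

[Ng] K. Y. Ng, *Groups of ribbon knots*, Topology 37 (1998).

[Oh] T. Ohtsuki (ed.), *Problems on invariants of knots and 3-manifolds*, Geom. Topol. Monogr. 4 (2002), arXiv:math/0406190.

[OTY] Y. Ohyama, K. Taniyama and S. Yamada, *Realization of Vassiliev invariants by unknotting number one knots*, Tokyo J. Math. 25 (2002).

[Ro] L. Rozansky, *The universal R-matrix, Burau representation, and the Melvin–Morton expansion of the colored Jones polynomial*, Adv. Math. 134 (1998).

[Sq] C. Squier, *The Burau representation is unitary*, Proc. Amer. Math. Soc. 90 (1984).

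[St] A. Stoimenow, *Vassiliev invariants and rational knots of unknotting number one*, arXiv:math/9909050.

[Tp] R. Trapp, *Twist sequences and Vassiliev invariants*, J. Knot Theory Ramifications 3 (1994).

[Tr] A. Tristram, *Some cobordism invariants for links*, Proc. Cambridge Philos. Soc. 66 (1969).

[We] H. Wenzl, *Hecke algebras of type $A_n$ and subfactors*, Invent. Math. 92 (1988).
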